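\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Hom}{{\rm Hom}}

\begin{document}
\title{K\"ahler structures on aspherical locally homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a solvable normal subgroup of the fundamental group of a compact aspherical K\"ahler manifold is finitely generated and virtually abelian. We then determine, up to finite covering and in every dimension, the compact K\"ahler manifolds which have the homotopy type of a closed aspherical locally homogeneous manifold: they are families of complex tori over Hermitian locally symmetric spaces.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, up to finite covering, which closed aspherical locally homogeneous manifolds admit K\"ahler structures (see Theorem 3). The main step is a restriction on the fundamental groups of all compact aspherical K\"ahler manifolds (see Theorem 1).
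\smallskip

A closed aspherical locally homogeneous Riemannian manifold can be written as $M=\Gamma\backslash G/K$, where $G$ is a Lie group with finitely many components, $K$ is a maximal compact subgroup and $\Gamma$ is a torsion-free cocompact lattice. A K\"ahler structure on $M$ is not assumed to have any relation with $G$.

In dimension four the problem was solved by Wall \cite{W}, using the classification of surfaces. In higher dimensions two extreme cases are known. For semisimple $G$ the answer follows from the theory of harmonic maps \cite{Siu,Sa,CT,JY,Mo}. For solvable $G$ it is Hasegawa's theorem \cite{H2,H3} that a K\"ahler solvmanifold is a finite quotient of a complex torus; Baues and Cort\'es \cite{BC} extended this to aspherical K\"ahler manifolds with virtually solvable fundamental group. To our knowledge the general case, in which $G$ has both a radical and a non-compact semisimple part, has remained open.
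\smallskip

Hasegawa's method is to argue with the fundamental group, written as an extension, instead of the Lie group. The group is virtually nilpotent by a theorem of Arapura and Nori \cite{AN} (see also \cite{De}), and then virtually abelian by the theorem on nilmanifolds \cite{BG,H1}. The geometry is then recovered from the group. We carry out this plan for a {\em normal subgroup} of the fundamental group. Such a subgroup is not known in advance to be a K\"ahler group, so neither of the two theorems applies to it, and we prove relative versions of both.
\medskip

\noindent{\bfseries Theorem 1.} {\em Let $\Gamma$ be the fundamental group of a compact aspherical K\"ahler manifold.

{\rm (1)} Every abelian normal subgroup $A$ of $\Gamma$ is finitely generated. The $\Gamma$-module $A\otimes\Q$ is semisimple, and the class of the extension $\Gamma$ in $H^2(\Gamma/A,A)$ has finite order.

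{\rm (2)} Every nilpotent normal subgroup of $\Gamma$ is abelian. Every virtually solvable normal subgroup is finitely generated and virtually abelian.}
\medskip

No linearity or residual finiteness is assumed. Asphericity cannot be dropped, since there are non-abelian torsion-free nilpotent K\"ahler groups \cite{Cam,CT2}. In particular the center of $\Gamma$ is finitely generated, and is a direct factor of a subgroup of finite index. For general closed aspherical manifolds, finite generation of the center is an old question arising from the work of Conner and Raymond \cite{CR}.

By a {\em Kuga manifold} over a K\"ahler manifold $B$ we mean a family of complex tori over $B$ of the explicit form described in Section 3. These manifolds are K\"ahler.
\medskip

\noindent{\bfseries Theorem 2.} {\em Let $f:X\to B$ be a holomorphic map of compact aspherical K\"ahler manifolds such that $f_*:\pi_1(X)\to\pi_1(B)$ is surjective with abelian kernel. Then $X$ is a Kuga manifold over $B$ with projection $f$; in particular $f$ is a submersion whose fibers are complex tori. If the kernel is virtually solvable, the same holds after passing to finite coverings of $X$ and $B$.}
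\medskip

\noindent{\bfseries Theorem 3.} {\em Let $M$ be a closed aspherical locally homogeneous manifold. Every compact K\"ahler manifold homotopy equivalent to $M$ has a finite covering which is biholomorphic to a Kuga manifold over a compact quotient of a bounded symmetric domain. In particular, some finite covering of $M$ admits a K\"ahler structure if and only if some finite covering of $M$ is diffeomorphic to such a Kuga manifold.}
\medskip

The base or the fiber may be a point, and these are the two known cases. Among other earlier results, the closest are those of Koll\'ar \cite{Ko}, Campana, Claudon and Eyssidieux \cite{CCE}, and Claudon \cite{Cl} on torus fibrations. They start from a fibration whose general fiber is a torus, or they produce one on a bimeromorphic model of a Shafarevich variety. They do not identify the solvable radical of the fundamental group with the fundamental group of the fiber.

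Several tools in our proofs are borrowed. Contracting the K\"ahler class with a central element and applying the Lefschetz theorem goes back to Benson and Gordon \cite{BG} and to Lupton and Oprea \cite{LO}. Twisting by a line bundle of small curvature is due to Gromov \cite{Gr}. Deforming a local system by rotating its Higgs field is due to Simpson \cite{Si}, and splitting a spectral sequence by dilations is Lieberman's trick.

\section{Fundamental results on K\"ahler manifolds and lattices}

We shall use the following results. Here $X$ is a compact K\"ahler manifold of complex dimension $n$ with K\"ahler form $\omega$.

\begin{list}{}{\topsep=5pt \leftmargin=10pt \itemindent=10pt \itemsep=3pt}
\item[(1)] (Corlette \cite{Co}, Simpson \cite{Si}.) Let $(E,D)$ be the flat bundle of a semisimple complex representation $W$ of $\pi_1(X)$. A harmonic metric gives a decomposition $D=\partial_E+\bar\partial_E+\theta+\theta^*$, where $\partial_E+\bar\partial_E$ is unitary and the Higgs field $\theta$ has type $(1,0)$. For $|t|=1$ the connection
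$$D_t=\partial_E+\bar\partial_E+t\theta+\bar t\theta^*$$
is flat, and its monodromy $W_t$ is irreducible if $W$ is. These structures pull back under holomorphic maps. Multiplication by $\omega^{n-1}$ is an isomorphism $H^1(X,W)\to H^{2n-1}(X,W)$.

Each class in $H^1(X,W)$ has a unique harmonic representative $\beta$, and a $1$-form is harmonic if and only if it is annihilated by $\bar\partial_E+\theta$ and $\partial_E+\theta^*$. Comparing types, we see that
$$\beta_t=t\beta^{1,0}+\beta^{0,1}$$
is then harmonic for $D_t$. Thus $H^1(X,W)\neq0$ implies $H^1(X,W_t)\neq0$.

\item[(2)] (Atiyah \cite{At}, in the form used by Gromov \cite{Gr}.) Let $\widehat X\to X$ be a Galois covering. Let $L$ be a Hermitian holomorphic line bundle on $\widehat X$ with curvature $t\omega$, $t>0$, which is isomorphic to its pull-back by every deck transformation. If
$$\int_X{\rm ch}(K_X)\,{\rm Td}(X)\,e^{t\omega/2\pi}\neq0,$$
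then $K_{\widehat X}\otimes L$ has a non-zero square integrable holomorphic section. Indeed the integral is the $L^2$-index, and the higher $L^2$-cohomology vanishes by Nakano's inequality.

\item[(3)] (Auslander \cite{Au}; see \cite{Ge}.) Let $\Gamma$ be a cocompact lattice in a connected Lie group $G$, and let $S$ be the quotient of $G$ by its largest closed amenable normal subgroup. Then $S$ is semisimple, with trivial center and no compact factor, and the image of $\Gamma$ in $S$ is a cocompact lattice. The kernel of $\Gamma\to S$ is amenable, hence virtually solvable by the Tits alternative applied to the adjoint representation.

\item[(4)] Let $Y$ be the quotient of the symmetric space of such a group $S$ by a torsion-free irreducible cocompact lattice, with $\dim_\R Y>2$. Every map $X\to Y$ is homotopic to a harmonic map \cite{ES}. If this harmonic map is surjective, then $Y$ is locally Hermitian symmetric and the map is holomorphic for one of the invariant complex structures. This is due to Siu \cite{Siu}, Sampson \cite{Sa} and Carlson and Toledo \cite{CT}, and for quotients of polydiscs to Jost and Yau \cite{JY} and Mok \cite{Mo}.

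\item[(5)] (Catanese \cite{Cat}.) A surjection with finitely generated kernel from $\pi_1(X)$ onto the fundamental group of a closed orientable surface of genus at least two is induced by a holomorphic map, for some complex structure on the surface.
\end{list}

\section{Kuga manifolds}

Let $B$ be a closed aspherical manifold with fundamental group $Q$, and let $V$ be a finite-dimensional real representation of $Q$. Let $\Gamma\subset V\rtimes Q$ be a subgroup which maps onto $Q$ and meets $V$ in a lattice $A$. It acts on $\widetilde B\times V$ by
$$(v,q)\cdot(y,w)=(qy,\,qw+v).$$
The quotient $M_\Gamma$ is a closed aspherical manifold with fundamental group $\Gamma$, and is a torus bundle over $B$.

Suppose now that $B$ is K\"ahler, and that $J_y$ $(y\in\widetilde B)$ is a smooth family of complex structures on $V$ with $J_{qy}=qJ_yq^{-1}$. The almost complex structure $J_B\oplus J_y$ descends to $M_\Gamma$. Its vector fields of type $(0,1)$ are generated by those of $\widetilde B$ and by the sections of $V^{0,1}_y$. It is therefore integrable if and only if $V^{0,1}_y$ is a holomorphic subbundle of $\widetilde B\times V_\C$.

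Suppose that this holds, and that $V$ has a $Q$-invariant symplectic form $\sigma$ such that each $\sigma(\cdot,J_y\cdot)$ is symmetric and positive definite. Then $\omega_B+\sigma$ is a K\"ahler form on $M_\Gamma$. We call $M_\Gamma$, with this complex structure, a {\em Kuga manifold} over $B$. The construction is that of \cite{Ku}, except that $\sigma$ need not be rational and there need not be a section.

\section{Abelian normal subgroups}

In this section and the next, $X$ is a compact aspherical K\"ahler manifold of dimension $n$, and $\Gamma=\pi_1(X)$. We identify the cohomology of $X$ with that of $\Gamma$. Let $A\neq1$ be an abelian normal subgroup of $\Gamma$. It is torsion-free of finite rank $k$, since $\Gamma$ has cohomological dimension $2n$. We put $A_\Q=A\otimes\Q$ and $V=A\otimes\R$.

The following lemma would be easy if $\Gamma/A$ were known to have finite rational cohomological dimension. We use analysis to avoid that hypothesis.
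\medskip

\noindent{\bfseries Lemma 1.} {\em The class $[\omega]$ is not in the image of $H^2(\Gamma/A,\R)$.}
\smallskip

{\em Proof.} Suppose that it is. This remains true if we shrink $A$, so we may assume that $A$ is generated by the conjugates of one element. Since $\Gamma$ is finitely generated, $A\subset\Z[1/m]^k$ for some $m$, in a suitable basis of $A_\Q$. For a prime $p$ not dividing $m$, the group $A/pA$ is finite and non-zero. Let $\chi$ be a non-trivial character of it. After passing to a finite covering of $X$, we may assume that $\chi$ is $\Gamma$-invariant.

On the universal covering $\widetilde X$ write $\omega=d\eta$ and $g^*\eta-\eta=d\varphi_g$ for $g\in\Gamma$. The constants
$$c(g,h)=\varphi_h+h^*\varphi_g-\varphi_{gh}$$
form a cocycle representing $\pm[\omega]$. By adding constants to the $\varphi_g$, we arrange that $c$ is the pull-back of a normalized cocycle of $\Gamma/A$. Then $a\mapsto\varphi_a$ is a $1$-cocycle of $A$ with values in $C^\infty(\widetilde X)$. It is a coboundary, because $A$ acts freely and properly. Changing $\eta$ by an exact form, which does not affect $c$, we obtain $\varphi_a=0$ for $a\in A$. It follows that $\eta$ and all the $\varphi_g$ are $A$-invariant.

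For $t>0$, let $\mathcal H_t$ be the Hilbert space of $(n,0)$-forms $\xi$ on $\widetilde X$ such that
$$(d-it\eta)\xi=0,\qquad a^*\xi=\chi(a)\xi\quad(a\in A),\qquad\int_{\widetilde X/A}|\xi|^2<\infty .$$
These are the $L^2$ holomorphic sections of $K\otimes L$ for a line bundle $L$ on $\widetilde X/A$ of curvature $t\omega$. The operators $T_g\xi=e^{-it\varphi_g}g^*\xi$ lift the deck transformations to $L$. They are unitary on $\mathcal H_t$ and satisfy
$$T_hT_g=e^{-itc(g,h)}T_{gh},\qquad T_a=\chi(a)\quad(a\in A).$$
The integral in Section 2 (2) is a polynomial of degree $n$ in $t$. Hence $\mathcal H_t\neq0$ for a sequence of values $t\to0$.

Evaluation of elements of $\mathcal H_t$ defines a non-zero $(n,0)$-form $s_t$ on $\widetilde X$ with values in the dual space $\mathcal H_t^*$. It satisfies
$$(d-it\eta)s_t=0,\qquad e^{-it\varphi_g}g^*s_t=T_g^{\rm tr}s_t .$$
The function $|s_t|$ is $\Gamma$-invariant, and we rescale $s_t$ so that its maximum is $1$.

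Let $H$ be an ultraproduct of the Hilbert spaces $\mathcal H_t^*$ along our sequence. Since $e^{-itc(g,h)}\to1$, the operators $T_g^{\rm tr}$ define a unitary representation of $\Gamma$ on $H$, in which $A$ acts by $\chi$. On a coordinate ball choose $\psi$ with $\bar\partial\psi=\eta^{0,1}$. The forms $e^{-it\psi}s_t$ are holomorphic and locally uniformly bounded. By the Cauchy estimates, the $s_t$ therefore define a holomorphic $H$-valued $n$-form $s$ with $\max|s|=1$, and $s$ is $\Gamma$-equivariant. So $s$ is a non-zero closed form on $X$ with coefficients in the flat bundle defined by $H$.

Since $A$ is abelian and acts on $H$ by a non-trivial character, $H^*(A,H)=0$. Hence $H^*(X,H)=H^*(\Gamma,H)=0$, and $s=d\tau$ for a smooth form $\tau$ with the same coefficients. By Stokes' theorem $\int_X\langle s\wedge s\rangle=0$. This is impossible for a non-zero form of type $(n,0)$. \enskip$\Box$
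\medskip

We next define contraction with $A$. Let $\Gamma$ act on $A$ by conjugation, and consider the homomorphisms $\mu,{\rm pr}:A\rtimes\Gamma\to\Gamma$ given by $\mu(a,g)=ag$ and ${\rm pr}(a,g)=g$. Let $W$ be a finite-dimensional real representation of $\Gamma/A$. The spectral sequence of ${\rm pr}$ has
$$E_2^{p,q}=H^p(\Gamma,\Lambda^qV^*\otimes W),$$
and the endomorphism $(a,g)\mapsto(2a,g)$ acts on this term by $2^q$. So the sequence degenerates, and the eigenspaces give a decomposition
$$H^j(A\rtimes\Gamma,W)=\bigoplus_qH^{j-q}(\Gamma,\Lambda^qV^*\otimes W)$$
compatible with cup products. For $x\in H^j(\Gamma,W)$, the component of $\mu^*x$ with $q=0$ is $x$. We denote the component with $q=1$ by
$$\iota x\in H^{j-1}(\Gamma,V^*\otimes W).$$
Then $\iota(xy)=\iota(x)y\pm x\,\iota(y)$. For $j=1$, the class $\iota x$ is the restriction $x|_A\in\Hom_\Gamma(A,W)$.
\medskip

\noindent{\bfseries Lemma 2.} {\em The class $\iota[\omega]\in H^1(\Gamma,V^*)$ is not zero.}
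\smallskip

{\em Proof.} Suppose that it is zero. The component of $\mu^*[\omega]$ with $q=2$ is the alternating form $\sigma=[\omega]|_A$. On the subgroup $A\times A$ the map $\mu$ is addition, and the component of $\mu^*\sigma$ with $q=1$ is $\sigma$ itself, regarded as a bilinear form. So $\sigma=0$, and $\mu^*[\omega]={\rm pr}^*[\omega]$.

Let $\widehat\Gamma$ be the central extension of $\Gamma$ by $\R$ with class $[\omega]$. Its pull-back by ${\rm pr}$ is $A\rtimes\widehat\Gamma$. Hence $\mu$ lifts to a homomorphism $\widehat\mu:A\rtimes\widehat\Gamma\to\widehat\Gamma$ which is the identity on $\R$. Its restriction to $\widehat\Gamma$ is an automorphism, so $\widehat\mu(A)$ is a normal subgroup of $\widehat\Gamma$, and it projects isomorphically onto $A$. Thus $\widehat\Gamma$ is the pull-back of the central extension $\widehat\Gamma/\widehat\mu(A)$ of $\Gamma/A$. This contradicts Lemma 1. \enskip$\Box$
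\medskip

\noindent{\bfseries Proposition 1.} {\em The $\Gamma$-module $A_\Q$ is semisimple, and there is a cocycle $\beta:\Gamma\to A_\Q$ whose restriction to $A$ is the identity.}
\smallskip

{\em Proof.} Assume first that $A_\Q$ is irreducible, so that $V$ is semisimple. By Lemma 2, the Lefschetz isomorphism in Section 2 (1) and Poincar\'e duality, there is $\beta\in H^1(\Gamma,V)$ with
$$\int_X\langle\beta,\iota[\omega]\rangle\,\omega^{n-1}\neq0 .$$
The class $\beta\,\omega^n$ has degree $2n+1$ and so vanishes. Applying $\iota$ to it and taking the trace on $V^*\otimes V$, we get
$${\rm tr}(\beta|_A)\int_X\omega^n=\pm n\int_X\langle\beta,\iota[\omega]\rangle\,\omega^{n-1}\neq0 .$$
Since $H^1(\Gamma,V)=H^1(\Gamma,A_\Q)\otimes\R$, some rational class also has non-zero restriction to $A$. By Schur's lemma this restriction is an automorphism of $A_\Q$, and we compose with its inverse.

In general, choose an irreducible submodule $W_1\subset A_\Q$ and apply the first case to $A\cap W_1$. The resulting cocycle $\beta_1:\Gamma\to W_1$ restricts on $A$ to an equivariant projection $p_1:A_\Q\to W_1$. Choose an irreducible submodule $W_2\subset\ker p_1$, then $W_3\subset\ker p_1\cap\ker p_2$, and so on. We obtain $A_\Q=\bigoplus W_i$, and the endomorphism $p=\sum p_i$ is triangular with identity blocks on the diagonal. We take $\beta=p^{-1}\sum\beta_i$. \enskip$\Box$
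\medskip

\noindent{\bfseries Proposition 2.} {\em The group $A$ is finitely generated, and the class of $\Gamma$ in $H^2(\Gamma/A,A)$ has finite order.}
\smallskip

{\em Proof.} Let $A'\subset A_\Q$ be the $\Gamma$-submodule generated by the values of $\beta$ on a finite generating set of $\Gamma$. Then $A\subset\beta(\Gamma)\subset A'\subset\Z[1/m]^k$ for some $m$. Also $dA'\subset A$ for some $d\ge1$, so $A'/A$ is finite. The cocycle $d\beta$ takes values in $A$ and restricts to multiplication by $d$. Hence the extension class is killed by $d$.

Put $Q=\Gamma/A$. The cocycle $\beta$ embeds $\Gamma$ as a subgroup of finite index in $\Gamma'=A'\rtimes Q$. Both groups have a spectral sequence with $E_2^{p,q}=H^p(Q,\Lambda^qV^*)$, so
$$H^{2n}(\Gamma',\R)=H^{2n}(\Gamma,\R)=\R .$$
This line lies in a single row $q$. So for every $j\ge1$ the endomorphism $\delta_j(a,g)=(ja,g)$ of $\Gamma'$ acts on it by $j^q$.

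Let $\Gamma_j=\Gamma\cap\delta_j^{-1}(\Gamma)$. The injection $\delta_j:\Gamma_j\to\Gamma$ is induced by a map of closed aspherical manifolds of degree $\pm[\Gamma:\delta_j\Gamma_j]$. Therefore
$$j^q\,[\Gamma:\Gamma_j]=[\Gamma:\delta_j\Gamma_j]=[A':jA']\,[\Gamma:\Gamma_j].$$
Taking for $j$ a prime not dividing $m$, we find $q=k$. Hence $\dim A'/pA'=k$ for every prime $p$. A lift of a basis of $A'/pA'$ spans a pure submodule of rank $k$ of the localization $A'\otimes\Z_{(p)}$, and so spans all of it. Applying this to the primes dividing $m$, we see that the denominators in $A'$ are bounded. So $A'$ and $A$ are finitely generated. \enskip$\Box$

\section{Proof of Theorem 1}

Part (1) is contained in Propositions 1 and 2. We prove part (2), first for nilpotent and then for solvable subgroups.

Let $N$ be a nilpotent normal subgroup which is not abelian, and let $A$ be the last non-trivial term of its lower central series. Then $N$ acts trivially on $A$, so the cocycle $\beta$ of Proposition 1 is a homomorphism on $N$. It therefore vanishes on $[N,N]\supset A$, while it is the identity on $A$. This is a contradiction.
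\smallskip

Let $N\neq1$ now be virtually solvable. Replacing it by its largest solvable normal subgroup, we may assume that it is solvable. Let $A$ be maximal among the abelian normal subgroups of $\Gamma$ contained in $N$.

We claim that the centralizer $C$ of $A$ in $N$ equals $A$. Otherwise, the inverse image of the last non-trivial term of the derived series of $C/A$ is a nilpotent normal subgroup of $\Gamma$. It is abelian by the first step, which contradicts the maximality of $A$. So $N/A$ embeds in $\Aut(A)={\rm GL}(k,\Z)$.

By part (1) and Clifford's theorem, $N$ acts semisimply on $A\otimes\C$. By the Lie--Kolchin theorem, the identity component of the Zariski closure of $N/A$ is then diagonalizable. Let $N_1\subset N$ be its inverse image. This group has finite index in $N$, is normal in $\Gamma$, and acts on $A\otimes\C$ through characters $\chi_1,\dots,\chi_r$. After passing to a finite covering of $X$, we may assume that $\Gamma$ fixes each $\chi_i$. We shall show that $|\chi_i|=1$.

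Let $W$ be an irreducible summand of $A\otimes\C$ on which $N_1$ acts by $\chi_i$. The projection of $\beta$ to $W$ is non-zero on $A$, so $H^1(\Gamma,W)\neq0$. By Section 2 (1), $W_t$ is irreducible and $H^1(\Gamma,W_t)\neq0$ for all $|t|=1$.

The restriction of $W_t$ to $A$ is a sum of conjugate characters. They must be trivial, since a non-trivial character of $A$ has no cohomology. As $N_1/A$ is abelian, the restriction of $W_t$ to $N_1$ is also a sum of conjugate characters $\psi$. For one of them, $H^0(N_1,\psi)$ or $H^1(N_1,\psi)$ is non-zero. If $\psi\neq1$, then $H^*(N_1/A,\psi)=0$ and $H^1(N_1,\psi)$ injects into $\Hom_{N_1}(A,\psi)$. Hence $\psi$ belongs to the finite set $\{1,\chi_1,\dots,\chi_r\}$, whose elements are fixed by $\Gamma$. So $N_1$ acts on $W_t$ by a single character from this set. By continuity in $t$, this character is $\chi_i$ for all $t$.

On the other hand, for $g\in\Gamma$ the number $\log|\det W_t(g)|$ is, up to a fixed sign, the integral of ${\rm tr}(t\theta+\bar t\theta^*)$ over a loop representing $g$. It changes sign when $t=1$ is replaced by $t=-1$. For $g\in N_1$ this gives $|\chi_i(g)|=|\chi_i(g)|^{-1}$, as required.

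Thus every element of $N_1/A$ is a diagonalizable integral matrix whose eigenvalues all have modulus one. By Kronecker's theorem it has finite order. A torsion subgroup of ${\rm GL}(k,\Z)$ is finite, so $A$ has finite index in $N$. This proves Theorem 1. \hfill$\Box$
\medskip

\noindent{\bfseries Remark.} By Theorem 1, a virtually solvable normal subgroup $N$ is a Bieberbach group. Let $A$ be its subgroup of translations, and let $\Gamma'$ be the kernel of $\Gamma\to\Aut(A/3A)$. The finite group $N/A$ acts faithfully on $A$, hence on $A/3A$ by Minkowski's lemma. So $\Gamma'$ has finite index in $\Gamma$ and $\Gamma'\cap N=A$.

\section{Proof of Theorem 2}

By the last remark it suffices to treat the case where the kernel $A$ of $f_*$ is abelian. Put $Q=\pi_1(B)$ and $V=A\otimes\R$. By Propositions 1 and 2, $A$ is a lattice in the semisimple representation $V$ of $Q$, and there is a class in $H^1(X,V)$ which restricts to the identity on $A$.

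Any closed real $V$-valued $1$-form whose class has this property has a primitive $u:\widetilde X\to V$. The periods of the form embed $\Gamma=\pi_1(X)$ in $V\rtimes Q$. The pair $(f,u)$ then induces a map
$$\Phi:X\longrightarrow M_\Gamma$$
over $B$, where $M_\Gamma$ is the torus bundle of Section 3. It is a homotopy equivalence of closed manifolds, so it is surjective and has degree $\pm1$. We shall construct a complex structure on $M_\Gamma$, and choose the form so that $\Phi$ is holomorphic.
\smallskip

Let $(E,D)$ be the flat bundle on $B$ defined by $V_\C$. Choose a harmonic metric {\em on $B$}, and pull it back to $X$ together with the connections $D_t$. Let $\beta$ be the harmonic representative on $X$ of our class. The form $\beta_t=t\beta^{1,0}+\beta^{0,1}$ is $D_t$-closed, and $A$ acts trivially in the monodromy of $D_t$. The restriction of $[\beta_t]$ to $A$ is therefore a $Q$-equivariant linear map, that is, a parallel homomorphism
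$$R_t:(E,D)\longrightarrow(E,D_t)$$
over $B$. We have $R_1={\rm Id}$. For a loop $\gamma$ in a fiber $f^{-1}(b)$, whose class lies in the lattice $A_b\subset V_b$, we have
$$R_t(b)[\gamma]=\int_\gamma\beta_t .$$
Define smooth endomorphisms of $E$ by $P=\frac12(R_1-R_{-1})$ and $P'=\frac12(R_1+R_{-1})$.

Let $b$ be a regular value of $f$. Since $\Phi$ has degree $\pm1$, some component $F$ of $f^{-1}(b)$ maps with non-zero degree to the torus $V_b/A_b$. Hence the classes of the loops in $F$ span $V_b$.

The restriction $\phi=\beta|_F$ takes values in the fixed vector space $E_b$, and $t\phi^{1,0}+\phi^{0,1}$ is closed for all $t$. So $\phi^{1,0}$ is holomorphic and $\phi^{0,1}$ is antiholomorphic. The periods of $\phi$ are real, so $\phi$ is real by the Hodge decomposition on $F$. The formula for $R_t(b)$ now gives
$$P[\gamma]=\int_\gamma\phi^{1,0},\qquad P'[\gamma]=\int_\gamma\phi^{0,1},\qquad R_t=tP+P',\qquad P'=\overline P$$
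at $b$. The forms $P\phi$ and $\phi^{1,0}$ have the same periods. By the Hodge decomposition again, $P\phi^{1,0}=\phi^{1,0}$ and $P\phi^{0,1}=0$. Thus $P^2\phi=P\phi$, and so $P^2=P$ at $b$.

The regular values are dense, so the identities
$$P^2=P,\qquad P+P'={\rm Id},\qquad P'=\overline P,\qquad R_t=tP+P'$$
hold on all of $B$. Hence $J=i(P-P')$ is a smooth complex structure on the real flat bundle defined by $V$, and $R_t$ is invertible with inverse $\bar tP+P'$.
\smallskip

The forms $R_t^{-1}\beta_t$ are $D$-closed, and their classes restrict to the identity on $A$. The same is true of their average over the circle, which is
$$\beta'=P\beta^{1,0}+P'\beta^{0,1}.$$
This form satisfies $\beta'\circ J_X=J\circ\beta'$, and so does its real part. We now use ${\rm Re}\,\beta'$ to define $M_\Gamma$ and $\Phi$. Then $d\Phi$ is complex linear for the almost complex structure $J_B\oplus J$.

The Nijenhuis tensor of this structure vanishes at the regular values of the surjective map $\Phi$, and therefore everywhere. So $M_\Gamma$ is a complex manifold and $\Phi$ is holomorphic. The K\"ahler class of $X$ is the pull-back of a class on $M_\Gamma$, so no fiber of $\Phi$ has positive dimension. A finite holomorphic map of degree one onto a manifold is biholomorphic.

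Finally, the restriction of the K\"ahler class to the fibers of $f$ is a $Q$-invariant element $\sigma\in\Lambda^2V^*$. It is a K\"ahler class on each torus $V_b/A_b$, so $\sigma(\cdot,J_b\cdot)$ is symmetric and positive definite. Thus $X$ is a Kuga manifold over $B$. \hfill$\Box$

\section{Locally homogeneous manifolds with K\"ahler structures}

We now prove Theorem 3. Let $X$ be a compact K\"ahler manifold homotopy equivalent to $M=\Gamma\backslash G/K$. We pass freely to finite coverings, so we may assume that $G$ is connected.

By Section 2 (3), $\Gamma$ maps onto a cocompact lattice $Q$ of a semisimple group $S$, with virtually solvable kernel. By Theorem 1 and the remark following its proof, we may assume that this kernel is a free abelian group $A$ of finite rank. We may further assume that $Q$ is torsion-free and is a product $Q_1\times\dots\times Q_l$ of irreducible lattices. Let $B=B_1\times\dots\times B_l$ be the corresponding locally symmetric space. By Proposition 1, $\Gamma$ embeds in $(A\otimes\R)\rtimes Q$, so $X$ is homotopy equivalent to a torus bundle $M_\Gamma$ over $B$.

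Suppose that $\dim_\R B_i>2$, and let $f_i:X\to B_i$ be a harmonic map inducing $\Gamma\to Q_i$. By the homotopy lifting property for $M_\Gamma\to B_i$, it lifts to a homotopy equivalence $X\to M_\Gamma$. So $f_i$ is surjective. By Section 2 (4), $B_i$ is locally Hermitian symmetric and $f_i$ is holomorphic.

Suppose that $B_i$ is a surface. The kernel of $\Gamma\to Q_i$ is an extension of $\prod_{j\neq i}Q_j$ by $A$, and so is finitely generated. By Section 2 (5), $\Gamma\to Q_i$ is induced by a holomorphic map $f_i:X\to B_i$ for some complex structure on $B_i$.

With these complex structures $B$ is a compact quotient of a bounded symmetric domain. The holomorphic map $f=(f_1,\dots,f_l)$ induces the surjection $\Gamma\to Q$ with kernel $A$. By Theorem 2, $X$ is a Kuga manifold over $B$. The last assertion of Theorem 3 follows because Kuga manifolds are K\"ahler. \hfill$\Box$
\medskip

\noindent{\bfseries Remark.} The proof gives a criterion in terms of the group. A finite covering of $M$ has the homotopy type of a compact K\"ahler manifold if and only if a subgroup of finite index in $\Gamma$ is an extension
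$$0\to\Z^{2k}\to\Gamma'\to\pi_1(B)\to1$$
with the following three properties:
\begin{list}{}{\topsep=3pt \leftmargin=25pt \itemsep=2pt}
\item[(a)] $B$ is a compact quotient of a bounded symmetric domain;
\item[(b)] the extension class has finite order;
\item[(c)] the monodromy on $\R^{2k}$ preserves a symplectic form, and admits an equivariant holomorphic map from $\widetilde B$ to the Siegel space of this form.
\end{list}

\section{Examples}

\noindent{\bfseries Example 1.} Let $Q\subset{\rm SL}(2,\R)$ be a torsion-free cocompact arithmetic lattice defined by an indefinite quaternion division algebra over $\Q$. For $m\ge1$ the representation
$$V_m={\rm Sym}^m\R^2\oplus{\rm Sym}^m\R^2$$
contains a $Q$-invariant lattice $A_m$. Then
$$M_m=(A_m\rtimes Q)\backslash(V_m\rtimes{\rm SL}(2,\R))/{\rm SO}(2)$$
is a closed aspherical locally homogeneous manifold. It is symplectic, since $V_m$ has an invariant symplectic form. Its fundamental group satisfies (a) and (b), and the representation $V_m$ is semisimple. The manifold $M_1$ is Kuga's family of abelian surfaces over a Shimura curve, and is K\"ahler.

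For $m\ge2$, no finite covering of $M_m$ has the homotopy type of a compact K\"ahler manifold. Otherwise, by the proof of Theorem 3, $V_m$ would be the monodromy of a Kuga manifold over a curve. The metric $\sigma(\cdot,J\cdot)$ is then harmonic, and its Higgs field maps one eigenbundle of $J$ to the other and kills the latter, so it has square zero. But the Higgs field of $V_m$ is induced by that of the standard representation $\R^2$, which is traceless and non-zero. A non-zero traceless endomorphism of $\C^2$ acts on ${\rm Sym}^m\C^2$ with non-zero square when $m\ge2$.
\medskip

\noindent{\bfseries Example 2.} Let $M$ be a bundle over any closed aspherical manifold, whose fiber is a solvmanifold not finitely covered by a torus. The fundamental group of the fiber is a solvable normal subgroup of $\pi_1(M)$ which is not virtually abelian. By Theorem 1, $M$ does not have the homotopy type of a compact K\"ahler manifold, whatever the base and the monodromy are. Taking the base to be a point, we recover the fact that a K\"ahler solvmanifold is finitely covered by a torus.
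\medskip

\noindent{\bfseries Remark.} We have not treated locally homogeneous manifolds which are not aspherical. Also, for an arbitrary compact aspherical K\"ahler manifold, Theorem 1 is a statement about the group only. We do not know whether a non-trivial abelian normal subgroup always forces a holomorphic fibration by tori on a finite covering. Theorem 2 proves this when the quotient map is induced by a holomorphic map to a compact aspherical K\"ahler manifold.

\end{document}
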